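\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ren}{\operatorname{Re}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fB}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Blowup without symmetry for the fractional NLS]
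{Finite-time blowup without symmetry for the focusing fractional NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B44, 35R11}
\keywords{fractional Schr\"odinger equation, finite-time blowup,
nonradial data, virial estimates, wave packets}

\begin{document}
\begin{abstract}
We prove finite-time blowup for the focusing fractional nonlinear
Schr\"odinger equation $\ii\partial_tu=|D|^\alpha u-|u|^pu$,
$1<\alpha<2$, for negative-energy data without symmetry or spatial
decay, in an explicit range of mass-supercritical powers. The range
includes every $p\ge4$ on the line, and the cubic equation in the plane
for $\frac43\le\alpha<2$. This removes the radial hypothesis from the
theorem of Boulenger, Himmelsbach and Lenzmann (J. Funct. Anal., 2016)
for these equations and data. The proof uses a bounded virial weight
that is determined at each time by the mass density. For the classical
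equation the motion of such a weight contributes a square. Here it
contributes the product of the mass current and the momentum, which has
no sign. We realize both factors as moments of one positive phase-space
density and bound their product by an explicit fraction of the kinetic
energy. The remaining errors are removed by averaging over the strength
of the weight. The resulting lifespan bound depends on the data only
through the mass and the energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The main result}
We study the focusing fractional nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
 \ii\partial_tu=|D|^\alpha u-|u|^pu,\qquad u(0)=u_0\in H^s(\R^d),
 \qquad 1<\alpha<2,\quad s\coloneqq\frac\alpha2,
\end{equation}
where $|D|^\alpha=(-\Delta)^s$. With $q\coloneqq p+2$, the mass, the
kinetic energy and the energy are
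\[
 M(u)\coloneqq\|u\|_2^2,\qquad K(u)\coloneqq\||D|^su\|_2^2,\qquad
 E(u)\coloneqq\frac12K(u)-\frac1q\|u\|_q^q .
\]
The scaling-critical regularity is $s_c=\frac d2-\frac\alpha p$. We work
in the range $0<s_c\le\frac12$, that is,
$\frac{2\alpha}d<p\le\frac{2\alpha}{d-1}$. When $d=1$ there is no upper
bound on $p$.

By a \emph{strong solution} on an interval $I\ni0$ we mean a function
\[
 u\in C(I;H^s)\cap L^p_{\rm loc}(I;L^\infty)
\]
that satisfies the Duhamel formula for \eqref{eq:nls} and conserves $M$
and $E$. Suppose that $d\le2$, or that $d=3$ and $\alpha>\frac32$. Then,
in our range of $p$, every $u_0\in H^s$ generates a maximal strong
solution, and $K(u(t))\to\infty$ at each finite endpoint of its lifespan
\cite{DinhLWP,HS}. For $d=1$ this follows from $H^s\subset L^\infty$.
For $d\ge2$ the condition required in \cite{DinhLWP} is
$s>\frac d2-\frac{\alpha}{\max\{p,2\}}$, which holds in the cases listed.

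Let $\theta\coloneqq\frac{dp}{2\alpha}>1$, and let $C_*$ be the best
constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
 \|w\|_q^q\le C_*M(w)^{\frac q2-\theta}K(w)^\theta .
\end{equation}
For $M>0$, the function
$\mathsf e(K)\coloneqq\frac K2-\frac{C_*}qM^{\frac q2-\theta}K^\theta$
attains its maximum $E_*(M)$ at a single point $K_*(M)>0$, and
\begin{equation}\label{eq:star}
 dp\,E_*(M)=\Bigl(\frac{dp}2-\alpha\Bigr)K_*(M).
\end{equation}
These are the energy and the kinetic energy of the ground state of mass
$M$; see \cite{FLS}. Finally, put
\begin{equation}\label{eq:kappa}
 \kappa\coloneqq\Bigl(\sup_{r>0}\frac{|r-r^{\alpha-1}|}{1+r^\alpha}\Bigr)^2,
 \qquad
 \sigma\coloneqq\frac{dp}2-\alpha-\alpha d\kappa,\qquad
 \lambda\coloneqq\frac{\sigma}{\frac{dp}2-\alpha}.
\end{equation}
We check in Lemma~\ref{lem:moment} that
\begin{equation}\label{eq:kappa-bounds}
 \kappa\le\Bigl(\frac{2-\alpha}\alpha\Bigr)^2\quad(1<\alpha<2),\qquad
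 \kappa\le\frac12\Bigl(\frac{2-\alpha}\alpha\Bigr)^2\quad
 \bigl(\tfrac43\le\alpha<2\bigr).
\end{equation}
The lower bound on $p$ in the theorem is the condition $\sigma>0$.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $1<\alpha<2$, and
\begin{equation}\label{eq:range}
 \frac{2\alpha}d+2\alpha\kappa<p\le\frac{2\alpha}{d-1}.
\end{equation}
Let $u$ be a strong solution of \eqref{eq:nls} on $I$, with mass $M>0$
and energy $E$. Assume that $E\le0$ or, more generally, that
\begin{equation}\label{eq:threshold}
 E<\lambda E_*(M),\qquad K(u_0)>K_*(M).
\end{equation}
Then $I$ is bounded, and its length is at most a constant depending only
on $d,\alpha,p,M$ and $E$.
\end{theorem}

\begin{corollary}\label{cor:examples}
In each of the following cases, every nonzero $u_0\in H^s(\R^d)$ with
$E(u_0)\le0$ generates a solution that blows up in finite time, both
forward and backward:
\begin{enumerate}
\item $d=1$, $1<\alpha<2$, and $p\ge4$;
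\item $d=2$, $\frac43\le\alpha<2$, and $2\le p\le2\alpha$;
\item $d=3$, $\frac32<\alpha<2$, and
 $\frac{2\alpha}3+\frac{(2-\alpha)^2}\alpha<p\le\alpha$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:limits}
The theorem does not cover the powers
$\frac{2\alpha}d\le p\le\frac{2\alpha}d+2\alpha\kappa$, the range
$s_c>\frac12$, or the energies $\lambda E_*\le E<E_*$. We make no claim
in these cases. The first and third restrictions come from
Lemma~\ref{lem:moment}, and they shrink at the rate $(2-\alpha)^2$ as
$\alpha\to2$. The second is used in Proposition~\ref{prop:sobolev}.
\end{remark}

\subsection{Previous results and the localization problem}
For the classical equation $\alpha=2$, Glassey \cite{Glassey} obtained
blowup from the convexity identity for $\int|x|^2|u|^2$. Ogawa and
Tsutsumi \cite{OT} replaced finite variance by radial symmetry. Without
either hypothesis, a fixed cutoff yields only the alternative of
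finite-time blowup or unbounded growth \cite{DWZ,HR}. Yang \cite{Yang}
recently excluded the second possibility for the three-dimensional cubic
equation, and \cite{Half} treats $0<s_c\le\frac12$.

For $\alpha<2$ the variance identity is lost, so spatial decay of the
data is of no direct help. Fr\"ohlich and Lenzmann \cite{FL} proved
blowup of radial boson stars. For \eqref{eq:nls}, where blowup had been
observed numerically \cite{KSM}, the basic result is due to Boulenger,
Himmelsbach and Lenzmann \cite{BHL}. They proved finite-time blowup of
radial $H^\alpha$ solutions when $d\ge2$, $0<s_c\le s$ and $p<2\alpha$,
under negative energy or the sharp ground-state condition. Nguyen and
Dinh \cite{ND} recently settled the radial mass-critical case. For
general data on $\R^d$, the criteria of Dinh \cite{DinhCrit} leave open
the possibility of growth in infinite time. To our knowledge,
Theorem~\ref{thm:main} is the first finite-time blowup theorem for
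\eqref{eq:nls} on $\R^d$ that imposes no symmetry. It also covers the
line, where there is no radial Sobolev inequality.

The obstruction is visible in the virial identity
\[
 \frac{\mathrm d}{\mathrm dt}\operatorname{Im}\int\bar u\,x\cdot\nabla u\dd x
 =\alpha K(u)-\frac{dp}q\|u\|_q^q .
\]
If $x$ is replaced by a fixed bounded field, the potential energy far
from the origin is lost from the right-hand side. That energy is
superlinear in $K(u)$. Hence it cannot be absorbed, however small the
exterior mass may be. The weight has to follow every piece of the
solution that concentrates.

Our starting point is an idea of Su and Zhao \cite{SZ}, introduced for
scattering in the three-dimensional energy-critical problem. They let
the mass density determine the radius of a Morawetz weight through an
implicit equation. The continuity equation then turns the variation of
the radius into a square, so that no bound on its speed is required. We
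let the density determine the entire weight in this way. Bounded virial
multipliers adapted to the mass also drive the blowup results
\cite{Yang,Half}. The use of a slope-constrained projection together
with logarithmic averaging should be credited to those papers. We
construct what we need directly and use none of their results.

All three works concern $\alpha=2$, where the mass current is twice the
momentum density. This proportionality is the source of the square. It
fails for \eqref{eq:nls}, and the current is moreover nonlocal. The new
part of the proof is the treatment of these two difficulties.

\subsection{Outline of the proof}
\paragraph{\textbf{\upshape The weight.}}
We treat one coordinate $z$ at a time. Let $\rho(z)$ be the corresponding
marginal of $|u|^2$. For $L>0$, a convex-envelope construction produces
disjoint intervals, called cells, on each of which $\rho$ has mean
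$L^{-1}$. Let $\Pi$ average a function over each cell and leave it
unchanged elsewhere. Our weight $X$ satisfies
\[
 0\le X\le LM,\qquad \partial_zX=L\Pi\rho\le1,\qquad
 \partial_tX=-L\Pi J,
\]
where $J$ is the mass current. Thus $X$ has slope one on the cells. At
points outside them, the maximal function of $\rho$ is $O(L^{-1})$. For
$s_c\le\frac12$ this prevents concentration, so almost all of the
potential energy is retained when $L$ is large.

\paragraph{\textbf{\upshape The action and the motion of the weight.}}
The weight is only Lipschitz. We therefore pair it with the momentum of
wave packets, in the spirit of \cite{CF}. A wave packet transform gives
a density $f(z,\zeta)\ge0$, and the action is $\int XP\dd z$ with
$P=\int\zeta_1f\dd\zeta$. The motion of the weight contributes
\[
 -L\int\Pi J\;\Pi P\dd z .
\]
Away from the endpoints of a cell, $J$ may be replaced by the
group-velocity moment $\alpha\int|\zeta|^{\alpha-2}\zeta_1f\dd\zeta$.
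An elementary inequality for positive measures then bounds this
contribution by $\alpha\kappa K(u)$, up to small errors. It takes the
place of the square in \cite{SZ}.

\paragraph{\textbf{\upshape The endpoint errors.}}
The errors at the endpoints need not be small for a single $L$. However,
a given frequency at a given point contributes appreciably only when its
local mass density is comparable to $L^{-1}$. An average over $n$ dyadic
values of $L$ therefore gains a factor $n^{-\frac12}$. The averaged
action $V$ obeys $V'\le-c(1+|V|^\alpha)$, which is impossible on a long
interval.

\subsection{Organization and notation}
Section~\ref{sec:reduction} states the virial estimate and introduces
the phase-space density. Section~\ref{sec:current} studies the mass
current, and Section~\ref{sec:weight} constructs the weight.
Section~\ref{sec:frozen} treats the dispersive and nonlinear terms, and
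Section~\ref{sec:motion} treats the motion of the weight. The proof is
completed in Section~\ref{sec:end}.

We use $\widehat w(\xi)=\int e^{-\ii x\cdot\xi}w\dd x$ and
$D=-\ii\nabla$. The pairing $\langle\cdot,\cdot\rangle$ is antilinear in
its first entry. Set
\[
 \omega(\xi)\coloneqq|\xi|^\alpha,\qquad F\coloneqq|u|^pu,\qquad
 \alpha'\coloneqq\frac\alpha{\alpha-1}>2 .
\]
The letter $N$ ranges over $2^{\mathbb Z}$, and
$\Omega_N\coloneqq\{N\le|\zeta|<2N\}$. Constants implicit in $\lesssim$
depend only on $d,\alpha,p$ and on fixed cutoff functions. Those in
$\lesssim_\eps$ may also depend on $\eps$. Neither kind depends on $u$,
$t$, $L$ or $N$.

We write $x=(z,x')\in\R\times\R^{d-1}$ and
$\|w(z)\|_\perp\coloneqq\|w(z,\cdot)\|_{L^2(\R^{d-1})}$, which is
$|w(z)|$ if $d=1$. A function of $z$ is also regarded as a function on
$\R^d$. The time variable is usually suppressed.

\section{Reduction to a virial estimate}\label{sec:reduction}

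\subsection{Trapping and the virial estimate}
Assume \eqref{eq:range}. By \eqref{eq:GN}, $E\ge\mathsf e(K(u(t)))$.
Since $\mathsf e>0$ on $(0,K_*]$, a nonzero datum with $E\le0$ satisfies
\eqref{eq:threshold}. Under \eqref{eq:threshold} we have $E<E_*$, so
$K(u(t))$ never equals $K_*$. By continuity and \eqref{eq:star},
\begin{equation}\label{eq:trap}
 K(u(t))>K_*\quad(t\in I),\qquad dp\,E<\sigma K_* .
\end{equation}
Theorem~\ref{thm:main} will follow from \eqref{eq:trap} and the next
estimate, which needs no hypothesis on the energy.

\begin{proposition}[Virial estimate]\label{prop:virial}
Let $1<\alpha<2$, $0<p\le\frac{2\alpha}{d-1}$, and $M,\eta>0$. There is
$C_0=C_0(d,\alpha,p,M,\eta)$ with the following property. For every
strong solution of mass $M$ on $I$, there is a locally absolutely
continuous $V:I\to\R$ such that $|V|\le C_0K(u)^{1/\alpha}$ and
\begin{equation}\label{eq:virial}
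 V'\le(\alpha+\alpha d\kappa+\eta)K(u)
      -\Bigl(\frac{dp}q-\eta\Bigr)\|u\|_q^q+\eta
\end{equation}
almost everywhere on $I$.
\end{proposition}

Fix such a solution for the rest of the paper. Since $0<s<1$, the
Gagliardo seminorm gives $\|F\|_{H^s}\lesssim\|u\|_\infty^p\|u\|_{H^s}$.
Thus $F\in L^1_{\rm loc}(I;H^s)$. Since $s>\frac12$, the marginal
\[
 \rho(z)\coloneqq\|u(z)\|_\perp^2
\]
is continuous, and $\|\rho\|_\infty\lesssim\|u\|_{H^s}^2$.

\subsection{The phase-space density}
Fix a real radial $g\in C_c^\infty(B(0,1))$ with $\|g\|_2=1$, and let
$0<\eps\le\frac1{10}$. For $\zeta\ne0$ define
\[
 \psi_\zeta(\xi)\coloneqq(\eps|\xi|)^{-\frac d2}
   g\Bigl(\frac{\zeta-\xi}{\eps|\xi|}\Bigr),\qquad
 u_\zeta\coloneqq\psi_\zeta(D)u,\qquad
 f(z,\zeta)\coloneqq\|u_\zeta(z)\|_\perp^2 .
\]
The symbol $\psi_\zeta$ is smooth and supported in
$|\xi-\zeta|\le2\eps|\zeta|$. We normalize by $|\xi|$, rather than by
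$|\zeta|$, in order to have the following exact moments.

\begin{lemma}\label{lem:packets}
There is $c_\eps=1+O(\eps)$ such that, for $\xi\ne0$,
\begin{gather*}
 \int\psi_\zeta(\xi)^2\dd\zeta=1,\qquad
 \int\zeta\,\psi_\zeta(\xi)^2\dd\zeta=\xi,\qquad
 \int\nabla\omega(\zeta)\psi_\zeta(\xi)^2\dd\zeta=c_\eps\nabla\omega(\xi),\\
 \int|\zeta|^\alpha\psi_\zeta(\xi)^2\dd\zeta=(1+O(\eps))|\xi|^\alpha .
\end{gather*}
\end{lemma}
\begin{proof}
For any function $b$, a change of variables gives
\[
 \int b(\zeta)\psi_\zeta(\xi)^2\dd\zeta=\int b(\xi+\eps|\xi|y)g(y)^2\dd y.
\]
This proves the first, second and fourth formulas. For $b=\nabla\omega$,
the result is homogeneous of degree $\alpha-1$ in $\xi$ and commutes with
orthogonal transformations. It is therefore a constant multiple of
$\nabla\omega(\xi)$, and the constant is $1+O(\eps)$.
\end{proof}

We shall use the moments
\[
 P\coloneqq\int\zeta_1f\dd\zeta,\qquad
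 \widetilde J\coloneqq\int\partial_1\omega(\zeta)f\dd\zeta,\qquad
 e\coloneqq\int|\zeta|^\alpha f\dd\zeta .
\]
By Plancherel's theorem and Lemma~\ref{lem:packets},
\begin{equation}\label{eq:e}
 \int e\dd z=\int|\zeta|^\alpha\|u_\zeta\|_2^2\dd\zeta=(1+O(\eps))K(u).
\end{equation}

\subsection{Local majorants}
Let $\chi\in C_c^\infty(\R^d\setminus\{0\})$ equal one on
$\frac1{10}\le|\xi|\le10$, and set $U_N\coloneqq\chi(D/N)u$. With
$\varphi_N(z)\coloneqq N\jb{Nz}^{-2}$, define
\[
 A_N\coloneqq\varphi_N*\|U_N(\cdot)\|_\perp^2,\qquad
 B_N\coloneqq\varphi_N*\rho .
\]
We have $\varphi_N*\varphi_N\lesssim\varphi_N$. Minkowski's inequality
and Cauchy--Schwarz give $\|U_N(z)\|_\perp^2\lesssim B_N(z)$.
Consequently,
\begin{equation}\label{eq:A}
 A_N\lesssim B_N,\qquad
 \|A_N\|_r\lesssim N^{1-\frac1r}\|U_N\|_2^2\quad(1\le r\le\infty),\qquad
 \sum_NN^\alpha\|A_N\|_1\lesssim K(u).
\end{equation}
Both majorants vary slowly at scale $N^{-1}$:
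\begin{equation}\label{eq:slow}
 A_N(z)\lesssim\jb{N(z-y)}^2A_N(y),\qquad
 B_N(z)\lesssim\jb{N(z-y)}^2B_N(y).
\end{equation}

For $\zeta\in\Omega_N$, the functions $N^{d/2}\psi_\zeta(N\,\cdot)$ form
a bounded family in $C_c^\infty(\{\frac12<|\xi|<3\})$. Hence
$u_\zeta=\psi_\zeta(D)U_N$, and the kernel of $\psi_\zeta(D)$ satisfies
\begin{equation}\label{eq:kernel}
 |\check\psi_\zeta(x)|\lesssim_\eps N^{\frac d2}\jb{Nx}^{-2d-10}.
\end{equation}
It follows as above that
\begin{equation}\label{eq:f-A}
 \int_{\Omega_N}f(z,\zeta)\dd\zeta\lesssim_\eps A_N(z).
\end{equation}

\section{The mass current}\label{sec:current}
The current $J$ is nonlocal. We show that it differs from
$c_\eps^{-1}\widetilde J$ by a sum of derivatives, each controlled by
the local majorants.

Write $\Xi=(\xi_1,\eta_1,\xi')\in\R^{d+1}$, $\xi=(\xi_1,\xi')$ and
$\eta=(\eta_1,\xi')$. For a symbol $b(\Xi)$, let
\[
 \fB[b](z)\coloneqq(2\pi)^{-d-1}\int e^{\ii z(\xi_1-\eta_1)}b(\Xi)\,
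   \widehat u(\xi)\,\overline{\widehat u(\eta)}\dd\Xi .
\]
Thus $\fB[1]=\rho$ and $\partial_z\fB[b]=\fB[\ii(\xi_1-\eta_1)b]$.

Call $b$ \emph{admissible of degree $\mu$} if it is homogeneous of degree
$\mu$ and if, near each $\Xi\ne0$, it has the form
$\beta_0+\beta_1|\xi|^\alpha+\beta_2|\eta|^\alpha$ with smooth $\beta_i$.
Write $b=\sum_Nb_N$, using a fixed smooth dyadic partition of unity with
$b_N$ supported in $\frac N2\le|\Xi|\le2N$.

\begin{lemma}\label{lem:bilinear}
If $b$ is admissible of degree $\mu$, then
$|\fB[b_N]|\le C_bN^\mu(A_NB_N)^{\frac12}$.
\end{lemma}
\begin{proof}
By scaling we may take $N=1$. On the support of $b_1$ we have
$\max\{|\xi|,|\eta|\}\ge\frac14$. A finite partition of unity and the
symmetry between $\xi$ and $\eta$ reduce the proof to the symbols $\beta$
and $\beta|\eta|^\alpha$, where $\beta$ is smooth and supported in
$\{\frac18\le|\xi|\le3,\ |\eta|\le3\}$.

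Take $w=u$ in the first case. In the second, take
$w=|D|^\alpha\chi_0(D)u$, where $\chi_0\in C_c^\infty$ equals one on
$|\eta|\le3$. The kernel of $|D|^\alpha\chi_0(D)$ is
$O(\jb x^{-d-\alpha})$, and its modulus has $x'$-integral
$O(\jb z^{-1-\alpha})$. As $\alpha>1$, in both cases
\[
 \varphi_1*\|w(\cdot)\|_\perp\lesssim\varphi_1*\rho^{\frac12}
 \lesssim B_1^{\frac12}.
\]
The quantity to be estimated is
\[
 \int\check\beta(y_1,y_2,y')\,
 \bigl\langle w(z+y_2,\cdot),\,U_1(z-y_1,\cdot-y')
 \bigr\rangle_{L^2(\R^{d-1})}\dd y_1\dd y_2\dd y' .
\]
Since $\check\beta$ is a Schwartz function, this is bounded by a constant
times
$(\varphi_1*\|U_1(\cdot)\|_\perp)(\varphi_1*\|w(\cdot)\|_\perp)
\lesssim(A_1B_1)^{1/2}$.
\end{proof}

Set $W_N\coloneqq N^{\alpha-1}(A_NB_N)^{\frac12}$.

\begin{proposition}\label{prop:current}
There is a real function $J\in C(I;L^1\cap L^{\alpha'})$ such that
$\partial_t\rho+\partial_zJ=0$. Moreover,
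\begin{equation}\label{eq:J}
 J=c_\eps^{-1}\widetilde J+\sum_N\partial_zH_N,\qquad
 N|H_N|+|\partial_zH_N|\lesssim_\eps W_N,
\end{equation}
where the series converges in $L^1$.
\end{proposition}
\begin{proof}
\emph{Step 1: The continuity equation.} Let
\[
 b^J(\Xi)\coloneqq\frac{\omega(\xi)-\omega(\eta)}{\xi_1-\eta_1}.
\]
Near a nonzero point with $\xi_1=\eta_1$, this equals
$\int_0^1\partial_1\omega(\eta+\tau(\xi-\eta))\dd\tau$ and is smooth.
Elsewhere the denominator does not vanish. Thus $b^J$ is admissible of
degree $\alpha-1$. Define $J\coloneqq\sum_N\fB[b^J_N]$.

By \eqref{eq:A}, and since $\|B_N\|_1\lesssim M$ and
$\|B_N\|_\infty\lesssim\|\rho\|_\infty$,
\[
 \|W_N\|_1\lesssim N^{\alpha-1}\|U_N\|_2\|u\|_2,\qquad
 \|W_N\|_{\alpha'}\lesssim
 N^{\alpha-\frac32+\frac1\alpha}\|U_N\|_2\|u\|_{H^s}.
\]
For $1<\alpha<2$, both powers of $N$ lie in $(0,s)$. Hence $u\mapsto J$
is a bounded quadratic map from $H^s$ to $L^1\cap L^{\alpha'}$, and $J$
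is continuous in time. It is real because $b^J$ is real and symmetric.

For real $Y\in C_c^\infty(\R)$, the nonlinearity does not contribute to
the derivative of $\int Y\rho$. Therefore
\[
 \frac{\mathrm d}{\mathrm dt}\int Y\rho\dd z
 =2\Ren\langle-\ii\omega(D)u,Yu\rangle=\int Y'J\dd z .
\]
For Schwartz functions, the second equality is the identity
$\fB[-\ii(\omega(\xi)-\omega(\eta))]=-\partial_z\fB[b^J]$. It extends to
$H^s$ by continuity.

\emph{Step 2: Comparison with the packet current.} We have
$\widetilde J=\sum_N\fB[\widetilde b_N]$, where
\[
 \widetilde b(\Xi)\coloneqq
 \int\partial_1\omega(\zeta)\psi_\zeta(\xi)\psi_\zeta(\eta)\dd\zeta .
\]
This symbol is homogeneous of degree $\alpha-1$. It vanishes unless
$|\xi|\sim|\eta|$, and it is smooth for $\Xi\ne0$. By
Lemma~\ref{lem:packets}, $c_\eps^{-1}\widetilde b=b^J$ on
$\{\xi_1=\eta_1\}$. Consequently
\[
 b\coloneqq\frac{b^J-c_\eps^{-1}\widetilde b}{\ii(\xi_1-\eta_1)}
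\]
is admissible of degree $\alpha-2$. Put $H_N\coloneqq\fB[b_N]$, and apply
Lemma~\ref{lem:bilinear} to $b$ and to $\ii(\xi_1-\eta_1)b$.
\end{proof}

\section{A density-dependent weight}\label{sec:weight}

\subsection{Choice of the weight}
Fix $L>0$ and a time $t$. Define
\[
 m(z)\coloneqq\int_{-\infty}^z\rho(y)\dd y,\qquad
 h(z)\coloneqq\frac{z^2}2-L\int_0^zm(y)\dd y .
\]
Then $h\in C^2$, $h''=1-L\rho$, and $h(z)\ge\frac{z^2}4-L^2M^2$. Let
$\underline h$ be the largest convex minorant of $h$, and let
$\cG\coloneqq\{\underline h=h\}$ be the closed contact set. The
components of $\R\setminus\cG$ are the \emph{cells}. The function
$\underline h$ is affine on each cell. Since it grows quadratically,
every cell is bounded.

At a point of $\cG$, a supporting line of $\underline h$ also supports
$h$. Hence $\underline h\in C^1$ and $\underline h'=h'$ on $\cG$. Set
\[
 \Psi\coloneqq\underline h',\qquad X(z)\coloneqq z-\Psi(z),\qquad
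 \delta(z)\coloneqq\operatorname{dist}(z,\cG).
\]
The same envelope describes sticky particles \cite{BG}, with $L$ in the
role of time.

For $w\in L^1_{\rm loc}(\R)$, let $\Pi w$ equal $w$ on $\cG$, and equal
the mean of $w$ over $\cC$ on each cell $\cC$. The operator $\Pi$ is a
positive self-adjoint projection and a contraction on every $L^r$.

\begin{lemma}\label{lem:weight}
The mean of $\rho$ over each cell is $L^{-1}$. The weight satisfies
\begin{equation}\label{eq:X}
 0\le X\le LM,\qquad 0\le\partial_zX=L\Pi\rho\le1 .
\end{equation}
In particular, $\Psi$ is $1$-Lipschitz and constant on each cell.
Furthermore,
\begin{equation}\label{eq:small}
 A_N(z)\lesssim B_N(z)\lesssim L^{-1}\jb{N\delta(z)}^2 .
\end{equation}
\end{lemma}
\begin{proof}
On a cell $(z_-,z_+)$ we have $h'(z_-)=h'(z_+)$, that is,
$z_+-z_-=L\int_{z_-}^{z_+}\rho$. On $\cG$ we have $X=Lm$, and $X$ has
slope one on the cells. The integrals of $\rho$ and $\Pi\rho$ agree
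between any two points of $\cG$. Thus $X$ is a primitive of $L\Pi\rho$.
Since $\Psi$ is nondecreasing, $\partial_zX\le1$. Finally, $X$ is
monotone and $\cG$ is unbounded in both directions, so $0\le X\le LM$.

If $a\in\cG$, the tangent to $h$ at $a$ lies below $h$. For $r>0$ this
gives
\[
 0\le\int_a^{a+2r}(a+2r-y)(1-L\rho(y))\dd y
  \le2r^2-Lr\int_a^{a+r}\rho .
\]
The same argument applies to the left of $a$. Therefore
$\int_{a-r}^{a+r}\rho\le4r/L$ for all $r>0$, and summing over dyadic
radii gives $B_N(a)\lesssim L^{-1}$. Now \eqref{eq:small} follows from
\eqref{eq:A} and \eqref{eq:slow}.
\end{proof}

\subsection{The time derivative}
Cells may appear, merge and split as $t$ varies. The envelope structure
allows us to differentiate $X$ without tracking them.

\begin{lemma}\label{lem:Xt}
For $t_0\in I$, the map $t\mapsto X(t)-X(t_0)$ is locally Lipschitz with
values in $L^2(\R)$. For almost every $t$,
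\begin{equation}\label{eq:Xt}
 \partial_tX=-L\Pi J,
\end{equation}
where $\Pi$ is defined by the cells at time $t$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:current}, $m(t)-m(t_0)+\int_{t_0}^tJ\dd\tau$ is
independent of $z$. It vanishes, because the first two terms tend to zero
as $z\to-\infty$ and the third is integrable. Thus
\[
 \partial_th(t,z)=k(t,z)\coloneqq L\int_0^zJ(t,y)\dd y .
\]
The function $k$ is continuous and is bounded by $L\|J(t)\|_1$. Passing
to the convex envelope does not increase uniform distances. Hence
$\underline h(t,z)$ is locally Lipschitz in $t$, uniformly in $z$.

Fix $(t,z)$. If $z$ belongs to a cell $(z_-,z_+)$ at time $t$, write
$z=\vartheta z_-+(1-\vartheta)z_+$. If $z\in\cG$, take $z_\pm=z$.
Convexity gives
\[
 \underline h(t',z)\le\vartheta h(t',z_-)+(1-\vartheta)h(t',z_+)
 \qquad(t'\in I),
\]
with equality at $t'=t$. Therefore, wherever $\partial_t\underline h$
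exists, it equals
\[
 k^\sharp(t,z)\coloneqq\vartheta k(t,z_-)+(1-\vartheta)k(t,z_+).
\]
As a function of $z$, $k^\sharp$ is a primitive of $L\Pi J$. For
$\phi\in C_c^\infty(\R)$ we obtain
\[
 \int\phi\,\bigl(X(t)-X(t_0)\bigr)\dd z
 =\int_{t_0}^t\!\int\phi'\,k^\sharp\dd z\dd\tau
 =-L\int_{t_0}^t\!\int\phi\,\Pi J\dd z\dd\tau .
\]
The bound $\|\Pi J\|_2\le\|J\|_2$ is locally uniform in time, and the
lemma follows.
\end{proof}

\subsection{The action}
Define
\begin{equation}\label{eq:action}
 V_L(t)\coloneqq\int X(t,z)P(t,z)\dd z .
\end{equation}
By \eqref{eq:X} and interpolation,
\begin{equation}\label{eq:V-bound}
 |V_L|\lesssim LM\,\||D|^{\frac12}u\|_2^2
 \le LM^{2-\frac1\alpha}K(u)^{\frac1\alpha}.
\end{equation}

To differentiate $V_L$, we first restrict $\zeta$ to
$\Omega^\ell\coloneqq\{2^{-\ell}\le|\zeta|<2^\ell\}$. Let
\[
 P^\ell\coloneqq\int_{\Omega^\ell}\zeta_1f\dd\zeta,\qquad
 \mathcal A^\ell\coloneqq\int_{\Omega^\ell}\zeta_1\,
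   \psi_\zeta(D)X\psi_\zeta(D)\dd\zeta .
\]
The operator $\mathcal A^\ell$ is bounded and self-adjoint, and
$\int XP^\ell\dd z=\langle u,\mathcal A^\ell u\rangle$. The function
$P^\ell$ is locally absolutely continuous in time with values in
$L^1\cap L^2$. By Lemma~\ref{lem:Xt} and the equation
$\partial_tu=-\ii\omega(D)u+\ii F$,
\begin{equation}\label{eq:identity}
 \frac{\mathrm d}{\mathrm dt}\int XP^\ell\dd z
 =\cD^\ell+\cN^\ell+\cW^\ell ,
\end{equation}
where
\begin{gather*}
 \cD^\ell\coloneqq\int_{\Omega^\ell}\zeta_1
   \langle u_\zeta,\ii[\omega(D),X]u_\zeta\rangle\dd\zeta,\qquad
 \cN^\ell\coloneqq2\Ren\langle\ii F,\mathcal A^\ell u\rangle,\\
 \cW^\ell\coloneqq-L\int(\Pi J)\,P^\ell\dd z .
\end{gather*}
We show below that each term converges as $\ell\to\infty$ for almost
every $t$. Each is also dominated, uniformly in $\ell$, by a function in
$L^1_{\rm loc}(I)$. We call this \emph{dominated convergence on $I$}.

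\section{The dispersive and nonlinear terms}\label{sec:frozen}

\subsection{The dispersive term}
On the support of one packet, $\omega$ is nearly affine. For this reason
one derivative of the weight is enough.

\begin{proposition}\label{prop:dispersive}
The terms $\cD^\ell$ converge dominatedly on $I$ to a function $\cD$ with
\[
 \cD\le\alpha\int|\zeta|^{\alpha-2}\zeta_1^2\,\|u_\zeta\|_2^2\dd\zeta
       +C\eps K(u).
\]
The constant $C$ is independent of $\eps$ and $L$.
\end{proposition}
\begin{proof}
The quantity
$\langle u_\zeta,\ii[\omega(D),X]u_\zeta\rangle
=2\Ren\langle-\ii\omega(D)u_\zeta,Xu_\zeta\rangle$
depends only on the values of $\omega$ on $B(\zeta,2\eps|\zeta|)$. On
this ball,
\[
 \omega(\xi)=\omega(\zeta)+\nabla\omega(\zeta)\cdot(\xi-\zeta)+r_\zeta(\xi),
\]
where $r_\zeta$ is the Taylor remainder multiplied by a real smooth
cutoff to $B(\zeta,4\eps|\zeta|)$. The functions
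\[
 y\longmapsto\eps^{-2}|\zeta|^{-\alpha}r_\zeta(\zeta+\eps|\zeta|y)
\]
are bounded in $C_c^\infty(B(0,5))$, uniformly in $\eps$ and $\zeta$.
Since $X$ is $1$-Lipschitz, Young's inequality gives
\[
 \|[r_\zeta(D),X]\|_{L^2\to L^2}\le\int|x|\,|\check r_\zeta(x)|\dd x
 \lesssim\eps|\zeta|^{\alpha-1}.
\]
Therefore
\[
 \zeta_1\langle u_\zeta,\ii[\omega(D),X]u_\zeta\rangle
 =\alpha|\zeta|^{\alpha-2}\zeta_1^2\int\partial_zX\,|u_\zeta|^2\dd x
  +O\bigl(\eps|\zeta|^\alpha\|u_\zeta\|_2^2\bigr).
\]
Use $0\le\partial_zX\le1$ and \eqref{eq:e}. The integral in $\zeta$
converges absolutely and is $O(K(u))$.
\end{proof}

\subsection{A weighted Sobolev inequality}
Set $\Phi_N(x)\coloneqq N^d\jb{Nx}^{-d-2}$ and
\[
 G_N(x)\coloneqq\jb{N\delta(z)}^{-1}(\Phi_N*|U_N|)(x).
\]
Roughly, $G_N$ is the part of $U_N$ that is not inside a cell by a margin
of one wavelength. These parts carry little potential energy. The proof
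uses Hedberg's pointwise optimization \cite{Hedberg}.

\begin{proposition}\label{prop:sobolev}
If $0<p\le\frac{2\alpha}{d-1}$, then
\[
 \Bigl\|\sum_NG_N\Bigr\|_q^q
 \lesssim L^{-\frac p2}K(u)+L^{-\frac p4}M^{1+\frac p4}.
\]
\end{proposition}
\begin{proof}
We have $\Phi_N(x)\le N^{d-1}\varphi_N(z)$. By Cauchy--Schwarz,
$\Phi_N*|U_N|\lesssim N^{\frac{d-1}2}A_N^{1/2}$. Hence \eqref{eq:A} and
\eqref{eq:small} give
\begin{equation}\label{eq:G}
 \|G_N\|_\infty\lesssim N^{\frac{d-1}2}
   \min\bigl\{L^{-\frac12},(NM)^{\frac12}\bigr\},\qquad
 \|G_N\|_2\lesssim\|U_N\|_2 .
\end{equation}

\emph{Step 1: High frequencies.} Let
$S\coloneqq(\sum_NN^\alpha G_N^2)^{1/2}$, so that
$\|S\|_2^2\lesssim K(u)$. The hypothesis on $p$ says that
$\frac{d-1}2\le\frac\alpha p$. Thus, pointwise,
\[
 \sum_{N\ge1}G_N\lesssim
 \sum_N\min\bigl\{L^{-\frac12}N^{\frac\alpha p},N^{-\frac\alpha2}S\bigr\}
 \lesssim L^{-\frac p{2q}}S^{\frac2q}.
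\]
The integral of the $q$th power is $O(L^{-p/2}K(u))$.

\emph{Step 2: Low frequencies.} For $N<1$, the geometric mean of the two
bounds in \eqref{eq:G} gives $\|G_N\|_\infty\lesssim(NM/L)^{1/4}$.
Interpolating with $L^2$, we find
\[
 \|G_N\|_q\lesssim(NM/L)^{\frac p{4q}}M^{\frac1q}.
\]
Summation over $N<1$ completes the proof.
\end{proof}

\subsection{The nonlinear term}
The exact first moment in Lemma~\ref{lem:packets} is needed here, because
$X$ itself is large.

\begin{proposition}\label{prop:nonlinear}
The terms $\cN^\ell$ converge dominatedly on $I$ to a function $\cN$ with
\[
 \cN\le-\Bigl(\frac pq-\eps\Bigr)\|u\|_q^q
  +C_\eps\bigl(L^{-\frac p2}K(u)+L^{-\frac p4}M^{1+\frac p4}\bigr).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: Expansion of the operator.} Insert
\[
 X(y_1)=X(x_1)+(y_1-x_1)-\bigl(\Psi(y_1)-\Psi(x_1)\bigr)
\]
into
$\mathcal A^\ell u(x)=\int_{\Omega^\ell}\zeta_1\int
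\check\psi_\zeta(x-y)X(y_1)u_\zeta(y)\dd y\dd\zeta$.
The kernel $-x_1\check\psi_\zeta(x)$ has symbol
$-\ii\partial_1\psi_\zeta$. With
$\mu_\ell(\xi)\coloneqq\int_{\Omega^\ell}\zeta_1\psi_\zeta(\xi)^2\dd\zeta$,
we obtain
\begin{equation}\label{eq:expansion}
 \mathcal A^\ell u=X\mu_\ell(D)u-\frac\ii2(\partial_1\mu_\ell)(D)u
   -\sum_{2^{-\ell}\le N<2^\ell}R_N,
\end{equation}
where
\[
 R_N(x)\coloneqq\int_{\Omega_N}\zeta_1\int\check\psi_\zeta(x-y)
   \bigl(\Psi(y_1)-\Psi(x_1)\bigr)u_\zeta(y)\dd y\dd\zeta .
\]
By Lemma~\ref{lem:weight},
\[
 |\Psi(y_1)-\Psi(x_1)|\le|x_1-y_1|\,\one_{\{|x_1-y_1|\ge\delta(x_1)\}}.
\]
By \eqref{eq:kernel},
$|u_\zeta|\lesssim_\eps N^{-d/2}\Phi_N*|U_N|$ for $\zeta\in\Omega_N$.
Use \eqref{eq:kernel} once more, together with $|\Omega_N|\sim N^d$ and
$\Phi_N*\Phi_N\lesssim\Phi_N$. This gives
\begin{equation}\label{eq:R}
 |R_N|\lesssim_\eps G_N .
\end{equation}

\emph{Step 2: Passage to the limit.} We have $|\mu_\ell|\lesssim|\xi|$
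and $|\partial_1\mu_\ell|\lesssim_\eps1$. By Lemma~\ref{lem:packets},
$\mu_\ell(\xi)=\xi_1$ on any given compact subset of
$\R^d\setminus\{0\}$ once $\ell$ is large. Hence
\[
 \mu_\ell(D)u\to-\ii\partial_1u\ \text{ in }H^{s-1}\subset H^{-s},\qquad
 (\partial_1\mu_\ell)(D)u\to u\ \text{ in }L^2 .
\]
Multiplication by the bounded Lipschitz function $X$ preserves $H^s$, and
$F\in L^1_{\rm loc}(I;H^s)$. Also $\|F\|_{q/(q-1)}=\|u\|_q^{q-1}$, and
$R\coloneqq\sum_NR_N$ converges in $L^q$ by \eqref{eq:R} and
Proposition~\ref{prop:sobolev}. These facts give dominated convergence on
$I$, with limit
\[
 \cN=-2\Ren\langle XF,\partial_1u\rangle-\|u\|_q^q
     -2\Ren\langle\ii F,R\rangle .
\]

\emph{Step 3: The sign.} For $u\in H^s\cap L^\infty$,
\[
 -2\Ren\langle XF,\partial_1u\rangle
 =\frac2q\int\partial_zX\,|u|^q\dd x\le\frac2q\|u\|_q^q .
\]
To justify the equality, mollify $u$. The derivatives converge strongly
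in $H^{-s}$, and the nonlinearities converge weakly in $H^s$. Thus
\[
 \cN\le-\frac pq\|u\|_q^q+2\|u\|_q^{q-1}\|R\|_q .
\]
Conclude by Young's inequality and Proposition~\ref{prop:sobolev}.
\end{proof}

\section{The contribution of the moving weight}\label{sec:motion}
By \eqref{eq:A} and \eqref{eq:f-A},
\[
 \Bigl\|\int_{\Omega_N}|\zeta|f\dd\zeta\Bigr\|_{L^\alpha_z}
 \lesssim_\eps N^{2-\frac1\alpha}\|U_N\|_2^2,\qquad
 0<2-\frac1\alpha\le\alpha .
\]
Hence $P^\ell\to P$ in $L^\alpha$, with norms
$O_\eps(\|u\|_{H^s}^2)$. Since $J\in C(I;L^{\alpha'})$, the terms
$\cW^\ell$ converge dominatedly on $I$ to
\begin{equation}\label{eq:W}
 \cW\coloneqq-\int\bigl(L^{\frac1{\alpha'}}\Pi P\bigr)
                  \bigl(L^{\frac1\alpha}\Pi J\bigr)\dd z .
\end{equation}

\subsection{Mean velocity and mean momentum}
The velocity and the momentum of a single packet point in the same
direction. Their averages need not do so. The next lemma limits the
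defect.

\begin{lemma}\label{lem:moment}
Let $\mu$ be a finite positive measure on $\R^d\setminus\{0\}$ with
$\int|\zeta|^\alpha\dd\mu<\infty$. Then
\begin{equation}\label{eq:moment}
 -\int\zeta_1\dd\mu\int\partial_1\omega\dd\mu
 \le\alpha\kappa\int\dd\mu\int|\zeta|^\alpha\dd\mu .
\end{equation}
The constant $\kappa$ satisfies \eqref{eq:kappa-bounds}.
\end{lemma}
\begin{proof}
The two sides have the same homogeneity when $\mu$ is multiplied by a
constant or dilated. We may therefore assume that
$\int\dd\mu=\int|\zeta|^\alpha\dd\mu=1$. Put $a=\int\zeta_1\dd\mu$ and
$b=\int|\zeta|^{\alpha-2}\zeta_1\dd\mu$. By \eqref{eq:kappa},
\[
 |a-b|\le\int\bigl||\zeta|-|\zeta|^{\alpha-1}\bigr|\dd\mu
 \le\sqrt\kappa\int(1+|\zeta|^\alpha)\dd\mu=2\sqrt\kappa .
\]
Thus $-ab\le\frac14(a-b)^2\le\kappa$, which is \eqref{eq:moment}.

Let $\vartheta=\frac{2-\alpha}\alpha\in(0,1)$. The substitution
$r=e^{2y/\alpha}$ gives
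\[
 \sqrt\kappa=\sup_{y>0}\frac{\sinh(\vartheta y)}{\cosh y}.
\]
By convexity, $\sinh(\vartheta y)\le\vartheta\sinh y$, so
$\sqrt\kappa\le\vartheta$. If $\alpha\ge\frac43$, then
$\vartheta\le\frac12$ and
$\sinh(\vartheta y)\le2\vartheta\sinh\frac y2$. Since
$\cosh y=1+2\sinh^2\frac y2\ge2\sqrt2\sinh\frac y2$, we get
$\sqrt\kappa\le\vartheta/\sqrt2$.
\end{proof}

\subsection{Packets in the interior of a cell}
For $\Lambda\ge1$, let
\[
 \Sigma\coloneqq\bigcup_N\{z:N\delta(z)>\Lambda\}\times\Omega_N,\qquad
 f^\flat\coloneqq\one_\Sigma f .
\]
Define $\rho^\flat$, $P^\flat$ and $J^\flat$ by integrating $f^\flat$ in
$\zeta$ against $1$, $\zeta_1$ and $\partial_1\omega$, respectively. All
three vanish on $\cG$.

\begin{lemma}\label{lem:interior}
There is $\Lambda=\Lambda(\eps)$ such that $L\Pi\rho^\flat\le1+\eps$.
\end{lemma}
\begin{proof}
Fix a cell $\cC=(z_-,z_+)$. Split $u=u^{\rm in}+u^{\rm out}$, where
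$u^{\rm in}=\one_\cC(z)u$. By Lemmas~\ref{lem:packets}
and~\ref{lem:weight},
\[
 \iint\|(\psi_\zeta(D)u^{\rm in})(z)\|_\perp^2\dd z\dd\zeta
 =\int_\cC\rho=\frac{|\cC|}L .
\]
Now let $z\in\cC$ and $y\notin\cC$. Then $|z-y|\ge\delta(z)$ and
$\varphi_N(z-y)\le\varphi_N(z_--y)+\varphi_N(z_+-y)$. By
\eqref{eq:kernel}, Cauchy--Schwarz and \eqref{eq:small},
\begin{align*}
 \int_{\Omega_N}\|(\psi_\zeta(D)u^{\rm out})(z)\|_\perp^2\dd\zeta
 &\lesssim_\eps\int_{\R\setminus\cC}N\jb{N(z-y)}^{-4}\rho(y)\dd y\\
 &\lesssim\frac{B_N(z_-)+B_N(z_+)}{(N\delta(z))^2}
 \lesssim\frac1{L(N\delta(z))^2}.
\end{align*}
Sum over $N>\Lambda/\delta(z)$ and integrate over $\cC$. The result is
$O_\eps(\Lambda^{-2}|\cC|/L)$. The triangle inequality in $L^2$ now gives
\[
 \int_\cC\rho^\flat\le(1+C_\eps\Lambda^{-1})^2\frac{|\cC|}L ,
\]
and it remains to choose $\Lambda$ large.
\end{proof}

Fix this $\Lambda$. By \eqref{eq:small}, there is $C_1=C_1(\eps)$ such
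that
\begin{equation}\label{eq:C1}
 N\delta(z)\le\Lambda\quad\Longrightarrow\quad
 LA_N(z)\le C_1\ \text{ and }\ LB_N(z)\le C_1 .
\end{equation}
The remaining packets will be measured by
\begin{align*}
 \mathsf a_L&\coloneqq L^{\frac1{\alpha'}}\sum_NN A_N\,\one_{\{LA_N\le C_1\}},\\
 \mathsf b_L&\coloneqq L^{\frac1\alpha}\sum_NN^{\alpha-1}
      \Bigl(\frac{A_N}L\Bigr)^{\frac12}\one_{\{LA_N\le C_1\}},
\end{align*}
and by
$\cE_L\coloneqq\|\mathsf a_L\|_\alpha^\alpha
+\|\mathsf b_L\|_{\alpha'}^{\alpha'}$.
These quantities no longer refer to the cells.

\begin{proposition}\label{prop:motion}
With $C$ independent of $\eps$ and $L$,
\[
 \cW\le(\alpha\kappa+C\eps)K(u)+C_\eps\cE_L .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: The interior packets.} On a cell $\cC$, apply
Lemma~\ref{lem:moment} to the measure
\[
 \dd\mu(\zeta)=\Bigl(\frac1{|\cC|}\int_\cC f^\flat(z,\zeta)\dd z\Bigr)\dd\zeta .
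\]
Its total mass is at most $(1+\eps)/L$ by Lemma~\ref{lem:interior}, and
its $\alpha$th moment is at most $\Pi e$. Thus
\begin{equation}\label{eq:main-cell}
 -L\,\Pi P^\flat\,\Pi J^\flat\le(1+\eps)\alpha\kappa\,\Pi e .
\end{equation}
H\"older's inequality for the same measure gives
\begin{equation}\label{eq:holder-cell}
 L^{\frac1{\alpha'}}|\Pi P^\flat|\lesssim(\Pi e)^{\frac1\alpha},\qquad
 L^{\frac1\alpha}|\Pi J^\flat|\lesssim(\Pi e)^{\frac1{\alpha'}}.
\end{equation}
Both estimates hold trivially on $\cG$.

\emph{Step 2: The endpoint terms.} Write
$\one_N\coloneqq\one_{\{N\delta\le\Lambda\}}$. We claim that
\begin{equation}\label{eq:endpoint}
 |\Pi\partial_zH_N|\lesssim_\eps\Pi(\one_NW_N).
\end{equation}
On $\cG$, and on cells with $N|\cC|\le2$, we have $\one_N=1$. There the
claim follows from \eqref{eq:J}. If $\cC=(z_-,z_+)$ and $N|\cC|>2$, then
\eqref{eq:J} and \eqref{eq:slow} give
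\[
 \Bigl|\int_\cC\partial_zH_N\Bigr|
 \lesssim_\eps\frac{W_N(z_-)+W_N(z_+)}N
 \lesssim\int_{\cC\cap\{N\delta\le1\}}W_N .
\]
This proves \eqref{eq:endpoint}.

By \eqref{eq:f-A} and $A_N\lesssim B_N$,
\[
 |P-P^\flat|\lesssim_\eps\sum_N\one_NNA_N,\qquad
 |\widetilde J-J^\flat|\lesssim_\eps\sum_N\one_NW_N .
\]
Combine these bounds with \eqref{eq:J}, \eqref{eq:C1} and
\eqref{eq:endpoint}. We obtain
\begin{equation}\label{eq:differences}
 L^{\frac1{\alpha'}}|\Pi P-\Pi P^\flat|\lesssim_\eps\Pi\mathsf a_L,\qquad
 L^{\frac1\alpha}|\Pi J-c_\eps^{-1}\Pi J^\flat|\lesssim_\eps\Pi\mathsf b_L .
\end{equation}

\emph{Step 3: Summation.} Expand the product in \eqref{eq:W}. Estimate
the interior term by \eqref{eq:main-cell} and \eqref{eq:e}. Estimate the
other three by \eqref{eq:holder-cell}, \eqref{eq:differences} and
H\"older's inequality. Since $\Pi$ is a contraction,
\[
 \cW\le(1+C\eps)\alpha\kappa K(u)
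 +C_\eps\Bigl(K(u)^{\frac1\alpha}\cE_L^{\frac1{\alpha'}}
   +K(u)^{\frac1{\alpha'}}\cE_L^{\frac1\alpha}+\cE_L\Bigr).
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{Averaging in the strength of the weight}
The hypothesis $\alpha<2$ enters the next lemma through the positivity of
$\frac1\alpha-\frac12$.

\begin{lemma}\label{lem:average}
If $\mathcal L\subset2^{\mathbb Z}$ has $n$ elements, then
\[
 \frac1n\sum_{L\in\mathcal L}\cE_L\lesssim_\eps n^{-\frac12}K(u).
\]
\end{lemma}
\begin{proof}
Fix $z$. Set $\beta_N\coloneqq N^\alpha A_N(z)$ and
$\beta\coloneqq\sum_N\beta_N$. By \eqref{eq:A},
$\int\beta\dd z\lesssim K(u)$, and we may assume $0<\beta<\infty$. Both
$\mathsf a_L(z)$ and $\mathsf b_L(z)$ have the form $\sum_Nt_N(L)$, where
\[
 t_N(L)\coloneqq\beta_N^{\frac1r}\bigl(L\beta_NN^{-\alpha}\bigr)^\nu\,
   \one_{\{L\beta_N\le C_1N^\alpha\}}.
\]
Here $(r,\nu)=(\alpha,\frac1{\alpha'})$ for $\mathsf a_L$, and
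$(r,\nu)=(\alpha',\frac1\alpha-\frac12)$ for $\mathsf b_L$. In both cases
$\nu>0$.

Put $N_*\coloneqq(L\beta)^{1/\alpha}$. The bounds
$\beta_N\le C_1N^\alpha/L$ and $\beta_N\le\beta$ give, respectively, the
two estimates in
\[
 t_N\lesssim_\eps\beta^{\frac1r}
 \min\bigl\{(N/N_*)^{\frac\alpha r},(N_*/N)^{\alpha\nu}\bigr\}.
\]
Hence $\sum_Nt_N^{1/2}\lesssim_\eps\beta^{1/(2r)}$, and
\[
 \Bigl(\sum_Nt_N\Bigr)^r
 \le\bigl(\sup_Nt_N\bigr)^{\frac r2}\Bigl(\sum_Nt_N^{\frac12}\Bigr)^r
 \lesssim_\eps\beta^{\frac12}\Bigl(\sum_Nt_N^r\Bigr)^{\frac12}.
\]
For fixed $N$, the sum over dyadic $L$ is geometric, so
$\sum_Lt_N(L)^r\lesssim_\eps\beta_N$. By Cauchy--Schwarz in $L$,
\[
 \frac1n\sum_{L\in\mathcal L}\Bigl(\sum_Nt_N(L)\Bigr)^r
 \lesssim_\eps\beta^{\frac12}\Bigl(\frac\beta n\Bigr)^{\frac12}.
\]
Integrate in $z$.
\end{proof}

\section{The virial estimate and blowup}\label{sec:end}

\begin{proof}[Proof of Proposition~\ref{prop:virial}]
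\emph{Step 1: One direction and one value of $L$.} Integrate
\eqref{eq:identity} in time and let $\ell\to\infty$. The left-hand side
converges because $P^\ell\to P$ in $L^1$, and the right-hand side
converges dominatedly on $I$. Thus $V_L$ is locally absolutely
continuous, with $V_L'=\cD+\cN+\cW$ almost everywhere.
Propositions~\ref{prop:dispersive}, \ref{prop:nonlinear}
and~\ref{prop:motion} give
\begin{align*}
 V_L'\le{}&\alpha\int|\zeta|^{\alpha-2}\zeta_1^2\|u_\zeta\|_2^2\dd\zeta
  +(\alpha\kappa+C\eps)K(u)-\Bigl(\frac pq-\eps\Bigr)\|u\|_q^q\\
 &+C_\eps\bigl(\cE_L+L^{-\frac p2}K(u)+L^{-\frac p4}M^{1+\frac p4}\bigr).
\end{align*}

\emph{Step 2: Sum over directions and average over $L$.} Let $V_{j,L}$ be
the action obtained with $x_j$ in place of $x_1$. The functions $u_\zeta$
do not depend on $j$. Define
\[
 V\coloneqq\frac1n\sum_{j=1}^d\ \sum_{i=n+1}^{2n}V_{j,2^i}.
\]
By \eqref{eq:e}, the first terms in Step~1 add up to
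$\alpha(1+O(\eps))K(u)$. Lemma~\ref{lem:average} then yields
\begin{align*}
 V'\le{}&\Bigl(\alpha+\alpha d\kappa+C\eps
   +C_\eps\bigl(n^{-\frac12}+2^{-\frac{np}2}\bigr)\Bigr)K(u)\\
 &-\Bigl(\frac{dp}q-d\eps\Bigr)\|u\|_q^q
   +C_\eps2^{-\frac{np}4}M^{1+\frac p4}.
\end{align*}
Choose $\eps$ small in terms of $\eta$, and then $n$ large in terms of
$\eps$, $\eta$ and $M$. This proves \eqref{eq:virial}. The bound on $|V|$
follows from \eqref{eq:V-bound}, with
$C_0\lesssim4^nM^{2-1/\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $K=K(u(t))$. By \eqref{eq:trap},
\[
 c\coloneqq\sigma-\frac{dp\max\{E,0\}}{K_*}>0,\qquad
 -\sigma K+dp\,E\le-cK .
\]
Substitute $\|u\|_q^q=\frac q2K-qE$ into \eqref{eq:virial}. This gives
\[
 V'\le-cK+\eta\Bigl(\bigl(1+\tfrac q2\bigr)K+q|E|+1\Bigr).
\]
Since $K>K_*$, we can fix $\eta$, depending on the data only through $M$
and $E$, so that $V'\le-\frac c2K$. We also have
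$K\ge C_0^{-\alpha}|V|^\alpha$. Hence
\[
 V'\le-c_1(1+|V|^\alpha),\qquad c_1=c_1(d,\alpha,p,M,E)>0 .
\]
This is a Riccati inequality of the kind used in \cite{BHL,OT}. Dividing
by $1+|V|^\alpha$ and integrating over $I$, we conclude that
\[
 |I|\le\frac1{c_1}\int_\R\frac{\mathrm dv}{1+|v|^\alpha}<\infty .
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
By the local theory recalled in Section~\ref{sec:intro}, it suffices to
check \eqref{eq:range}. For $1<\alpha<2$ we have
$\alpha+\frac{(2-\alpha)^2}\alpha<2$. By \eqref{eq:kappa-bounds}, the
lower endpoint in \eqref{eq:range} is at most
\[
 2\alpha+\frac{2(2-\alpha)^2}\alpha<4,\qquad
 \alpha+\frac{(2-\alpha)^2}\alpha<2,\qquad
 \frac{2\alpha}3+\frac{(2-\alpha)^2}\alpha
\]
in the three cases, respectively. The upper bounds on $p$ are those of
\eqref{eq:range}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHL}
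T.~Boulenger, D.~Himmelsbach and E.~Lenzmann,
\emph{Blowup for fractional NLS},
J. Funct. Anal. \textbf{271} (2016), 2569--2603.

\bibitem{BG}
Y.~Brenier and E.~Grenier,
\emph{Sticky particles and scalar conservation laws},
SIAM J. Numer. Anal. \textbf{35} (1998), 2317--2328.

\bibitem{CF}
A.~C\'ordoba and C.~Fefferman,
\emph{Wave packets and Fourier integral operators},
Comm. Partial Differential Equations \textbf{3} (1978), 979--1005.

\bibitem{DinhLWP}
V.~D. Dinh,
\emph{Well-posedness of nonlinear fractional Schr\"odinger and wave
equations in Sobolev spaces},
Int. J. Appl. Math. \textbf{31} (2018), 483--525.

\bibitem{DinhCrit}
V.~D. Dinh,
\emph{Blow-up criteria for fractional nonlinear Schr\"odinger equations},
Nonlinear Anal. Real World Appl. \textbf{48} (2019), 117--140.

\bibitem{DWZ}
D.~Du, Y.~Wu and K.~Zhang,
\emph{On blow-up criterion for the nonlinear Schr\"odinger equation},
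Discrete Contin. Dyn. Syst. \textbf{36} (2016), 3639--3650.

\bibitem{Half}
\emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations
with $0<s_c\le1/2$}, preprint, arXiv:2612.14554 (2026).

\bibitem{FLS}
R.~L. Frank, E.~Lenzmann and L.~Silvestre,
\emph{Uniqueness of radial solutions for the fractional Laplacian},
Comm. Pure Appl. Math. \textbf{69} (2016), 1671--1726.

\bibitem{FL}
J.~Fr\"ohlich and E.~Lenzmann,
\emph{Blowup for nonlinear wave equations describing boson stars},
Comm. Pure Appl. Math. \textbf{60} (2007), 1691--1705.

\bibitem{Glassey}
R.~T. Glassey,
\emph{On the blowing up of solutions to the Cauchy problem for nonlinear
Schr\"odinger equations},
J. Math. Phys. \textbf{18} (1977), 1794--1797.

\bibitem{Hedberg}
L.~I. Hedberg,
\emph{On certain convolution inequalities},
Proc. Amer. Math. Soc. \textbf{36} (1972), 505--510.

\bibitem{HR}
J.~Holmer and S.~Roudenko,
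\emph{Divergence of infinite-variance nonradial solutions to the 3D NLS
equation},
Comm. Partial Differential Equations \textbf{35} (2010), 878--905.

\bibitem{HS}
Y.~Hong and Y.~Sire,
\emph{On fractional Schr\"odinger equations in Sobolev spaces},
Commun. Pure Appl. Anal. \textbf{14} (2015), 2265--2282.

\bibitem{KSM}
C.~Klein, C.~Sparber and P.~Markowich,
\emph{Numerical study of fractional nonlinear Schr\"odinger equations},
Proc. R. Soc. A \textbf{470} (2014), 20140364.

\bibitem{ND}
N.~U.~C. Nguyen and V.~D. Dinh,
\emph{Finite-time blow-up for the radial mass-critical fractional
nonlinear Schr\"odinger equation},
preprint, arXiv:2611.22003 (2026).

\bibitem{OT}
T.~Ogawa and Y.~Tsutsumi,
\emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation},
J. Differential Equations \textbf{92} (1991), 317--330.

\bibitem{SZ}
Q.~Su and Z.~Zhao,
\emph{Scattering below the ground state for the three-dimensional
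focusing energy-critical NLS},
preprint, arXiv:2609.30228 (2026).

\bibitem{Yang}
B.~Yang,
\emph{Finite-time blowup for the 3D focusing cubic nonlinear
Schr\"odinger equation},
preprint, arXiv:2611.40675 (2026).

\end{thebibliography}
\end{document}
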